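\documentclass[12pt]{article}
\usepackage[margin=1in, a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\def\RR{{\mathbb R}}
\def\SS{{\mathbb S}}
\def\eps{{\varepsilon}}
\def\la{\langle}
\def\ra{\rangle}
\numberwithin{equation}{section}

\newtheorem{theorem}{\sc Theorem\rm}[section]
\newtheorem{lemma}[theorem]{\sc Lemma\rm}
\newtheorem{proposition}[theorem]{\sc Proposition\rm}

\begin{document}
\title{Uniqueness of the degree-one Ginzburg-Landau vortex among all critical points in the unit ball\\ in dimensions $n\geq 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ginzburg-Landau system for $\RR^n$-valued maps on the unit ball $B\subset\RR^n$ with $u(x)=x$ on $\partial B$. For $n\geq4$ and every $\eps>0$, we prove that the radially symmetric vortex is the only solution, with no minimality or stability assumption. For $n=3$ we prove the same when $\eps\leq 1/12$ or $\eps\geq 1/\sqrt{10}$.
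\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The radially symmetric vortex is now known to be the only minimizer of the Ginzburg-Landau energy in the unit ball with its boundary values, in every dimension \cite{INSZ-CRAS,CLWY,IN}. A stronger question is whether the energy has any other critical point. For the disk this is Open Problem 2.1 of Brezis \cite{Brezis23}, recently settled by Deng, Li, Liu and Ma \cite{DLLM}. Here we prove that there is no other critical point when $n\geq4$, and when $n=3$ outside an explicit compact interval of values of $\eps$.

Let $B$ be the unit ball of $\RR^n$ and $\eps>0$. A critical point of
\[
\mathcal E_\eps(u)=\int_B\Big[\frac12|\nabla u|^2+\frac1{4\eps^2}(1-|u|^2)^2\Big]\,dx
\]
with the vortex boundary condition is a map $u\in H^1\cap L^4(B,\RR^n)$ which solves
\begin{equation}\label{Eq:GL}
-\Delta u=\frac1{\eps^2}(1-|u|^2)u\ \text{ in }\mathcal D'(B),\qquad u(x)=x\ \text{ on }\partial B.
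\end{equation}
The vortex solution is $u_\eps(x)=f_\eps(|x|)\frac{x}{|x|}$, where $f_\eps$ is the unique solution of
\[
f_\eps''+\frac{n-1}{r}f_\eps'-\frac{n-1}{r^2}f_\eps=-\frac1{\eps^2}(1-f_\eps^2)f_\eps,\qquad f_\eps(0)=0,\quad f_\eps(1)=1.
\]

\begin{theorem}\label{Thm:Main}
Let $n\geq4$ and $\eps>0$, or let $n=3$ and $\eps\in(0,\frac1{12}]\cup[\frac1{\sqrt{10}},\infty)$. Then $u_\eps$ is the only solution of \eqref{Eq:GL}.
\end{theorem}

Minimizers exist and solve \eqref{Eq:GL}. So, for these $n$ and $\eps$, Theorem \ref{Thm:Main} contains the theorem of Ignat and Nguyen \cite{IN}, and it also rules out all other local minimizers and all saddle points. One expects uniqueness for every $n\geq2$ and $\eps>0$. We fall short of this: the case $n=3$, $\frac1{12}<\eps<\frac1{\sqrt{10}}$ remains open, because our error terms are too large there.

The symmetry question goes back to Bethuel, Brezis and H\'elein \cite[Problem 10]{BBH}. For large $\eps$ the energy is strictly convex and uniqueness is immediate. In the disk, small $\eps$ was treated by Pacard and Rivi\`ere \cite{PR}. Minimality of $u_\eps$ for all $\eps$ is due to Ignat, Nguyen, Slastikov and Zarnescu \cite{INSZ-CRAS,INSZ-ENS} for $n\geq7$, to Chen, Liu, Wei and Yang \cite{CLWY} for $n=2$, and to Ignat and Nguyen \cite{IN} for all $n\geq2$; local minimality had been proved in \cite{IN-IHP}. These works compare energies, and they do not exclude critical points of higher energy. For arbitrary critical points in the disk, see the partial result of Ji and Sheng \cite{JS} and the full result \cite{DLLM}. We know the latter only through its statement in \cite{CLWY2}, and we do not use it. We are not aware of an earlier uniqueness theorem for \eqref{Eq:GL} with $n\geq3$ and $\eps$ small.

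We now outline the proof. Its starting point is the method of Mironescu \cite{Mironescu} for entire solutions, extended to $n\geq3$ by Millot and Pisante \cite{MP} and Pisante \cite{Pisante}: divide $u$ by a radial profile and write a Pohozaev identity centred at a zero of $u$. In the ball, this gives $u=u_\eps$ as soon as $u(0)=0$. The difficulty is that a ball cannot be translated, so one has to prove that the zero is at the centre.

If $n\geq7$, or if $\eps$ is not too small, we obtain $u(0)=0$ from the identity centred at the origin and a Hardy-type estimate for the spherical mean. The threshold $n\geq7$ arises as in \cite{INSZ-CRAS}. In the remaining cases we centre the identity at a zero $a\neq0$ and combine it with the conservation law for translations. This produces a boundary gain of order $|a|^2$. Let $F_\eps$ be the profile of the entire vortex. If $|a|\geq\frac12$, dividing by $F_\eps(|x-a|)$ gives a contradiction. For small $|a|$ the gain is lost in the boundary layer of $f_\eps$, and we divide instead by
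\[
F_\eps(|x-a|)\,\frac{f_\eps(|x|)}{F_\eps(|x|)},
\]
which has its core at $a$ and its boundary layer along $\partial B$. All errors are then $O(|a|^2)$, and we check that they are smaller than the gain. The quotient $f_\eps/F_\eps$ is taken from the energy comparisons in \cite{CLWY,IN}, and we rely on the bounds for $F_\eps$ proved in \cite{IN}. No minimality result is used.

Section \ref{Sec2} contains the Pohozaev identity and deduces Theorem \ref{Thm:Main} from two propositions. Section \ref{Sec3} gives the estimates for the profiles. The two propositions are proved in Sections \ref{Sec4} and \ref{Sec5}. The appendix evaluates some spherical averages.

\section{Reduction to the location of a zero}\label{Sec2}

Set $m=n-1$ and $R=1/\eps$. After rescaling, $u$ solves
\begin{equation}\label{Eq:GLR}
\Delta u+(1-|u|^2)u=0\ \text{ in }B_R,\qquad u=x/R\ \text{ on }\partial B_R.
\end{equation}
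For each unit vector $e$, Kato's inequality shows that $(u\cdot e-1)_+\in H_0^1$ is subharmonic. Hence $|u|\leq1$, and $u$ is smooth on $\overline B_R$.

Let $f$ and $F$ be the solutions of $G''+\frac mrG'-\frac m{r^2}G+(1-G^2)G=0$, $G(0)=0$, with $f(R)=1$ and $F(\infty)=1$. Both are increasing, $f/r$ and $F/r$ are smooth positive functions of $r^2$, and $f>F$ on $(0,R]$ (see \cite{HH,INSZ-ODE} and \cite[Section 1]{IN}).

Given $a\in B_R$, we write $y=x-a=r\theta$ with $\theta\in\SS^{n-1}$. A dot denotes $r\partial_r$, $\nabla_\theta$ is the gradient on $\SS^{n-1}$, and $\la\cdot\ra$ is the mean over $\theta$. We put $d\mu=|\SS^{n-1}|^{-1}r^{-n}dx$. Let $g$ be the product of $r$ and a smooth positive function on $\overline B_R$. Define
\begin{gather*}
v=\frac ug,\qquad s=|v|^2,\qquad V=\frac14r^2g^2(1-s)^2,\\
b=n-2+\frac{2\dot g}{g},\qquad \zeta=\nabla_\theta\log g,\qquad S=r^2\Big(\frac{\Delta g}g+1-g^2\Big)-m,
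\end{gather*}
and
\begin{align*}
H&=\tfrac12\big(|\dot v|^2-|\nabla_\theta v|^2+ms\big)-V,\qquad Z=r^{1-n}\big(H\theta+\dot v\cdot\nabla_\theta v\big),\\
D&=b|\dot v|^2+2(\zeta\cdot\nabla_\theta v)\cdot\dot v+S\,v\cdot\dot v+2(1+\dot g/g)V.
\end{align*}

\begin{lemma}\label{Lem:Poh}
We have $\dot H+\operatorname{div}_\theta(\dot v\cdot\nabla_\theta v)=-D$. If $u(a)=0$, then $\la H\ra\to0$ as $r\to0$, and for every smooth function $\rho$ of $r^2$,
\begin{equation}\label{Eq:Poh}
\frac1{|\SS^{n-1}|}\int_{\partial B_R}\rho Z\cdot\nu+\int_{B_R}(\rho D-\dot\rho H)\,d\mu=0,
\end{equation}
where $\nu=x/R$.
\end{lemma}

\begin{proof}
Equation \eqref{Eq:GLR} reads
\[
\ddot v+\Delta_\theta v+b\dot v+2\zeta\cdot\nabla_\theta v+(m+S)v+r^2g^2(1-s)v=0.
\]
Multiplying by $\dot v$ gives the first claim, that is, $\operatorname{div}Z=-r^{-n}D$. If $u(a)=0$, then $v=A\theta+O(r)$ for some matrix $A$, and the same expansion holds for $\dot v$ and $\nabla_\theta v$. The components of $A\theta$ are eigenfunctions of $-\Delta_\theta$ with eigenvalue $m$, so $\la H\ra\to0$. Also $D=O(r^2)$. The divergence theorem in $B_R\setminus B_t(a)$, with $t\to0$, gives \eqref{Eq:Poh}.
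\end{proof}

Take $a=0$ and $g=f$. Then $\zeta=0$, $S=0$, $b>n-2$, and $v=\theta$ on $\partial B_R$. Hence $h=\la H\ra$ satisfies
\begin{equation}\label{Eq:h}
\dot h\leq-b\la|\dot v|^2\ra,\qquad h(R)=\tfrac12\la|\dot v|^2\ra\geq0.
\end{equation}

\begin{lemma}\label{Lem:Centre}
If $u(0)=0$, then $u=f(|x|)\,x/|x|$.
\end{lemma}

\begin{proof}
We have $h(0^+)=0$, so \eqref{Eq:h} forces $\dot v\equiv0$. Thus $v\equiv\theta$.
\end{proof}

Table \ref{Tab} lists the constants used for $3\leq n\leq6$. The columns $d_n,p_n,\beta_n$ are explained in Section \ref{Sec3}, and $\Gamma_n,\sigma_n$ in Section \ref{Sec5}.

\begin{table}[h]
\centering
\caption{Constants for $3\leq n\leq 6$}\label{Tab}
\smallskip
\begin{tabular}{c|cc|ccc|cc}
\hline\hline
$n$&$R_0^2$&$R_1^2$&$d_n$&$p_n$&$\beta_n$&$\Gamma_n$&$\sigma_n$\\ \hline
$3$&$10$&$144$&$9/4$&$28/9$&$0.130$&$0.28$&$0.47$\\
$4$&$30$&$30$&$49/16$&$11/3$&$0.356$&$0.65$&$0.75$\\
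$5$&$60$&$60$&$4$&$17/4$&$0.324$&$0.70$&$0.75$\\
$6$&$100$&$100$&$5$&$101/20$&$0.311$&$1.14$&$0.75$
\end{tabular}
\end{table}

\begin{proposition}\label{Prop:Small}
If $n\geq7$, or if $3\leq n\leq6$ and $R\leq R_0$, then $u(0)=0$.
\end{proposition}

\begin{proposition}\label{Prop:Large}
If $3\leq n\leq6$ and $R\geq R_1$, then $u$ has no zero in $B_R\setminus\{0\}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
One of the two propositions applies. Since $u$ has degree one on $\partial B_R$, it has a zero, so $u(0)=0$ in both cases. Lemma \ref{Lem:Centre} concludes the proof.
\end{proof}

\section{Estimates for the radial profiles}\label{Sec3}

In this section $3\leq n\leq6$. Put
\[
q=\frac{\dot F}F,\qquad \delta=r^2(1-F^2),\qquad W=F^{-2},\qquad Y=W-1,\qquad\kappa=r^2Y.
\]
The equation for $F$ becomes
\begin{equation}\label{Eq:q}
\dot q=(1-q)(q+m)-\delta.
\end{equation}
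We use the following facts, proved for $n\geq3$ in \cite[Proposition 3.1, proof of Lemma 3.2, Corollary 3.5]{IN}: $q(0)=1$, $r^2q\to m$ as $r\to\infty$, and on $(0,\infty)$
\begin{equation}\label{Eq:IN}
0<1-F^2<q<1,\qquad 2q(1-q)<-\dot q<3q(1-q).
\end{equation}

\begin{lemma}\label{Lem:F}
The following hold on $(0,\infty)$.
\begin{enumerate}[(i)]
\item $\delta\leq(1-q)(m+4q)\leq d_n$ and $r^2q\geq(1-q)(m+3q)$.
\item $\kappa$ and $r^2qW$ are decreasing, $m\leq\kappa\leq m+4q$, and $r^2qW\leq m+4$.
\item $r^2q\leq p_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Eq:q} and \eqref{Eq:IN}, $(1-q)(m+3q)\leq\delta\leq(1-q)(m+4q)$ and $\delta\leq r^2q$. The number $d_n$ is the maximum of $(1-t)(m+4t)$ on $[0,1]$. This proves (i).

Next, $\dot\kappa=2r^2W(1-F^2-q)<0$ and $(\log r^2qW)^{\boldsymbol\cdot}=2-2q+\dot q/q<0$. Since $F^2>1-q$, we have $\kappa=\delta W\leq m+4q$. Also $\kappa\geq\delta\geq m(1-q)\to m$ as $r\to\infty$. Both $\kappa$ and $r^2qW$ tend to $F'(0)^{-2}$ at $0$. This proves (ii).

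For (iii) it suffices to consider a local maximum of $r^2q$. There $\dot q=-2q$, so $q<\frac13$ by \eqref{Eq:IN}, and $\ddot q\leq4q$. Differentiating \eqref{Eq:q} gives $\ddot q=(1-m-2q)\dot q-2(1+q)\delta+2r^2q$. Eliminating $\delta$ by \eqref{Eq:q}, we find $r^2q\leq m+(6-m)q-mq^2-q^3$. The number $p_n$ is the maximum of $m+(6-m)t-mt^2$ on $[0,\frac13]$.
\end{proof}

In particular, for $R\geq R_1$,
\begin{equation}\label{Eq:WR}
W(R)\leq\frac{R^2}{R^2-d_n}\leq1.114.
\end{equation}
Now let $k=f/F$, $N=\dot k/(r^2k)$ and $\beta=\dot k(R)/k(R)$. Note that $k(R)^2=W(R)$.

\begin{lemma}\label{Lem:k}
On $(0,R]$ we have $k>1$, $\dot k>0$ and $N\leq\beta/R^2$. If $R\geq R_1$, then $\beta\leq\beta_n$.
\end{lemma}

\begin{proof}
A profile is determined by its slope at $0$, so $k>1$ on $[0,R]$. The equation
\begin{equation}\label{Eq:k}
\ddot k+(n-2+2q)\dot k=r^2F^2k(k^2-1)
\end{equation}
gives $\dot k>0$. The functions $\chi=k\dot k/(k^2-1)$ and $N$ are positive, tend to $0$ at $0$, and satisfy
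\[
\dot\chi=r^2f^2-(n-2+2q)\chi-(1+k^{-2})\chi^2,\qquad \dot N=f^2-F^2-(n+2q+r^2N)N.
\]
Where $\dot\chi=0$ we have $\ddot\chi>0$, because $r^2f^2$ increases while $q$ and $k^{-2}$ decrease. Where $\dot N=0$ we have $f^2-F^2\geq nN$. Since $(f^2-F^2)^{\boldsymbol\cdot}=2(q+\chi)(f^2-F^2)$ and $\chi\geq r^2N$, we get $\ddot N\geq2(n-1)r^2N^2>0$ there. Thus $\chi$ and $N$ are increasing.

From $\dot\chi(R)\geq0$, the number $t=\chi(R)/R^2$ satisfies $(2R^2-d_n)t^2+(n-2)t\leq1$. Moreover $\beta=\delta(R)t\leq d_nt$. The inequality for $t$ fails when $R\geq R_1$ and $t\geq\beta_n/d_n$.
\end{proof}

\section{Small balls and high dimensions}\label{Sec4}

\begin{proof}[Proof of Proposition \ref{Prop:Small}]
Suppose that $u(0)\neq0$. Take $a=0$ and $g=f$, and write $\bar v=\la v\ra$ and $E=\la|\dot v|^2\ra$. Then $\bar v(R)=0$, $E>0$ near $0$, and $|h|+|\bar v|^2=O(r^{-2})$. The Poincar\'e inequality $\la|\nabla_\theta v|^2\ra\geq m(\la s\ra-|\bar v|^2)$ gives $E\geq2h-m|\bar v|^2$.

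Suppose that on an interval $(0,r_1]$ we have functions $b_0$ and $\psi>0$ such that, with $c=\frac12(\psi^2+m)$ and $\alpha=2(b_0-c/\psi)$,
\begin{equation}\label{Eq:Ric}
b_0<b,\qquad\dot\psi\geq\psi^2-b_0\psi+m,\qquad\alpha\geq0,\qquad\lim_{r\to0}\alpha>2,
\end{equation}
and $\psi$ is bounded. Let $L=h-c|\bar v|^2$, so that $E\geq2L+\psi^2|\bar v|^2$. By \eqref{Eq:h} and the inequality $2|\bar v||\dot{\bar v}|\leq\psi|\bar v|^2+E/\psi$,
\[
\dot L\leq-(b-c/\psi)E+\psi(c-\dot\psi)|\bar v|^2\leq-(b-b_0)E-\alpha L.
\]
The integrating factor $\exp\int\alpha\,dr/r$ is $o(r^2)$ at $0$. Hence
\begin{equation}\label{Eq:Lneg}
L<0\quad\text{on }(0,\min(r_1,R)].
\end{equation}
Since $L(R)=h(R)\geq0$, this is a contradiction if $r_1\geq R$.

\medskip\noindent\underline{Case 1:} $n\geq7$. The constants $b_0=n-2$ and $\psi=\frac{n-2}2$ satisfy \eqref{Eq:Ric} on $(0,R]$, because $(n-2)^2\geq4m$.

\medskip\noindent\underline{Case 2:} $3\leq n\leq6$. Take $b_0=n-2+2q$, which is less than $b$ as $\dot k>0$. Let $X=(1-q)/q$ and $\psi=1+\frac2nX$. By \eqref{Eq:IN}, $\dot X\geq2X$, so
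\[
\psi^2-b_0\psi+m-\dot\psi\leq X^2\Big(\frac4{n^2}-\frac{2(n-2)}{n(1+X)}\Big).
\]
The right side is nonpositive up to the radius $r_1$ at which $q=\frac2{n(n-2)}$. On $(0,r_1]$ we have $1\leq\psi\leq m$, so $2c/\psi\leq n\leq2b_0$, and $\alpha\to n$ at $0$. Thus \eqref{Eq:Ric} holds, and we may assume $r_1<R$.

By \eqref{Eq:h}, the Cauchy-Schwarz inequality and $\bar v(R)=0$,
\[
|\bar v(r_1)|^2\leq I\,h(r_1),\qquad I:=\int_{r_1}^R\frac{dr}{rb_0}.
\]
Lemma \ref{Lem:F}(i) gives $q\geq m/(r^2+m)$, and therefore
\[
I\leq\frac1{2n}\log\frac{R_0^2}{r_1^2}+\frac1{n(n-2)}\log\frac{(n-2)R_0^2+nm}{(n-2)r_1^2+nm}.
\]
The same lemma bounds $r_1$ from below, and $\psi(r_1)=m-\frac2n$. We obtain:
\[
\begin{array}{c|cccc}
n&3&4&5&6\\ \hline
r_1^2\geq&2&11.25&28.6&57.75\\
c(r_1)\leq&1.889&4.625&8.48&13.39\\
I\leq&0.4993&0.2146&0.1166&0.0666
\end{array}
\]
In each case $c(r_1)I<1$. So $L(r_1)\geq0$, which contradicts \eqref{Eq:Lneg}.
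\end{proof}

\section{Zeros away from the centre}\label{Sec5}

Throughout this section, $3\leq n\leq6$, $R\geq R_1$, and $u(a)=0$ with $a=\tau Re$, $|e|=1$, $0<\tau<1$. We derive a contradiction, which proves Proposition \ref{Prop:Large}.

The ray from $a$ in the direction $\theta$ meets $\partial B_R$ at distance $R\lambda(\theta)$, making an angle $\phi$ with the normal. With $z=\theta\cdot e$ and $\ell^2=1-\tau^2$,
\begin{equation}\label{Eq:geom}
\sin^2\phi=\tau^2(1-z^2),\qquad\lambda=\cos\phi-\tau z,\qquad\lambda(\theta)\lambda(-\theta)=\ell^2.
\end{equation}
Inside $\la\cdot\ra$, functions of $r$ are now evaluated at $r=R\lambda$.

\subsection{The boundary term}

Define
\[
\begin{array}{lll}
\gamma=(1+\tau^2)^{1-n/2},&\Gamma(\tau)=\tau^2\big(\frac{m(n-2)}{2n}-\frac{1-\gamma}2\big)&\text{if }n=3,4,\\[4pt]
\gamma=0,&\Gamma(\tau)=\frac m{2n}\tau^2(n-3-\tau^2)&\text{if }n=5,6.
\end{array}
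\]
On $(0,1)$, $\Gamma$ increases and $\Gamma/\tau^2$ decreases. Evaluating at $\tau=\frac12$ gives
\begin{equation}\label{Eq:Gamma}
\Gamma(\tau)\geq\Gamma_n\min(\tau^2,\tfrac14).
\end{equation}

\begin{lemma}\label{Lem:Bdry}
Let $g=F(r)j(|x|)$, where either $j\equiv1$, or $j=k$ and $\tau\leq\frac12$. Let $\beta'=Rj'(R)/j(R)$, which is $0$ or $\beta$. If $\rho=\rho(r)\geq1$, then
\begin{multline}\label{Eq:Bdry}
\frac{j(R)^2}{|\SS^{n-1}|}\int_{\partial B_R}\rho Z\cdot\nu\geq\Gamma(\tau)-\frac{3\beta'^2\tau^2}{4n}\\
+\Big\la\frac{\rho W-1}2\big(m(1-\lambda^2)-\lambda^2\tan^2\phi\big)-\frac\rho2Wq^2\tan^2\phi-\frac\rho4r^2W(1-g^2)^2\Big\ra.
\end{multline}
\end{lemma}

\begin{proof}
On $\partial B_R$ put $\xi=\nu\cdot e$, $e_T=e-\xi\nu$ and $\omega=\rho W\lambda^{2-n}$. Split $w=R\partial_\nu u-\beta'\nu$ into tangential and normal parts, $w=w_T+w_\nu\nu$. Let $d\nu$ and $d\theta$ be the normalized spherical measures. Then
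\begin{gather*}
\lambda^2=1+\tau^2-2\tau\xi,\qquad\lambda\cos\phi=1-\tau\xi,\qquad d\theta=\lambda^{-n}(1-\tau\xi)\,d\nu,\\
Rg\nabla v=(\mathrm{Id}-\nu\otimes\nu)+w\otimes\nu-qRr^{-2}\,\nu\otimes y.
\end{gather*}
Substituting in $Z$, we find that the left side of \eqref{Eq:Bdry} equals
\begin{equation}\label{Eq:flux}
\int\omega\Big[\frac{1-\tau\xi}2\Big(|w|^2+\frac{q^2+m}{\lambda^2}-m-\frac{R^2}2(1-g^2)^2\Big)-\tau w_T\cdot e_T-qw_\nu\Big]d\nu.
\end{equation}
Multiplying \eqref{Eq:GLR} by $\partial_eu$ and integrating, we get
\[
\int\Big[\frac\xi2|w|^2+\beta'\xi w_\nu+w_T\cdot e_T\Big]d\nu=0.
\]
We add $\gamma\tau$ times this identity to \eqref{Eq:flux}. The coefficient of $\frac12|w|^2$ becomes
\[
K=\omega(1-\tau\xi)+\gamma\tau\xi\ \geq\ K_1:=\lambda^{2-n}(1-\tau\xi)+\gamma\tau\xi.
\]
If $n=3,4$, then $\gamma\lambda^{n-2}=(1-\frac{2\tau}{1+\tau^2}\xi)^{(n-2)/2}$, so
\begin{equation}\label{Eq:K1}
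\lambda^{n-2}K_1\geq1-\frac{2\tau^2\xi^2}{1+\tau^2},\qquad\gamma\lambda^{n-2}(\xi)+\gamma\lambda^{n-2}(-\xi)\leq2.
\end{equation}
In all cases $K_1>0$, and we can minimize over $w$ pointwise.

\emph{Tangential part.} Writing $K=K_1+(K-K_1)$, we have
\[
\frac K2|w_T|^2+\tau(\gamma-\omega)w_T\cdot e_T\geq-\frac{\tau^2(1-\xi^2)}2\Big[\frac{(\gamma-\lambda^{2-n})^2}{K_1}+\frac{\omega-\lambda^{2-n}}{1-\tau\xi}\Big].
\]
The second term integrates to $-\frac12\la(\rho W-1)\lambda^2\tan^2\phi\ra$. For $n=5,6$, the first integrates to $-\frac12\la\lambda^2\tan^2\phi\ra$. For $n=3,4$, we use \eqref{Eq:K1} and the mean value formula $\int\lambda^{2-n}d\nu=1$; the first term then integrates to at least
\[
-\frac{\tau^2}2\int\lambda^{n-2}(\gamma-\lambda^{2-n})^2d\nu\geq-\frac{\tau^2}2(1-\gamma).
\]
By Lemma \ref{Lem:Avg}, in both cases the first term and $\frac m2\la1-\lambda^2\ra$ add up to at least $\Gamma(\tau)$.

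\emph{Normal part.} The minimum of $\frac K2w_\nu^2-(\omega q-\gamma\tau\beta'\xi)w_\nu$ is
\[
-\frac{\omega q^2}{2(1-\tau\xi)}+\gamma\tau\xi\,\frac\omega K\Big(\frac{q^2}{2(1-\tau\xi)}+\beta'q\Big)-\frac{(\gamma\tau\beta'\xi)^2}{2K}.
\]
The first term and the term with $q^2$ in \eqref{Eq:flux} together give $-\frac12\la\rho Wq^2\tan^2\phi\ra$. The other two vanish for $n=5,6$, so let $n=3,4$. For $\xi>0$, the functions $q$ and $(1-\tau\xi)^{-1}$ are larger at $\xi$ than at $-\xi$. The same holds for $\omega/K$, since by \eqref{Eq:K1}
\[
\frac K\omega(-\xi)-\frac K\omega(\xi)=\tau\xi\Big(2-\frac\gamma{\omega(\xi)}-\frac\gamma{\omega(-\xi)}\Big)\geq0.
\]
So the second term has a nonnegative integral. The third is nonzero only if $\tau\leq\frac12$. In that case \eqref{Eq:K1} bounds its integral below by $-\frac{\gamma(1+\tau^2)}{1-\tau^2}\frac{\beta'^2\tau^2}{2n}\geq-\frac{3\beta'^2\tau^2}{4n}$.

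The remaining terms of \eqref{Eq:flux} appear unchanged in \eqref{Eq:Bdry}.
\end{proof}

\subsection{The case $\tau\geq1/2$}

Take $g=F(r)$ and $\rho=1$. Then $\zeta=0$, $S=0$ and $D\geq0$. By \eqref{Eq:Poh}, \eqref{Eq:Gamma} and \eqref{Eq:Bdry},
\begin{equation}\label{Eq:A}
0\geq\frac{\Gamma_n}4+J,\qquad J:=\Big\la Y\Big(\frac m2-\frac\delta4\Big)-\frac\kappa{2R^2}(m+\tan^2\phi)-\frac12Wq^2\tan^2\phi\Big\ra.
\end{equation}
The last term in $J$ is large when $a$ is close to $\partial B_R$. We remove it by an integration by parts. Let $T=\tau z/\cos\phi\in(-1,1)$. From \eqref{Eq:geom},
\[
|\nabla_\theta\log\lambda|^2=\tan^2\phi,\qquad\Delta_\theta\log\lambda=T(m+\tan^2\phi).
\]
For $\Phi(r)\geq0$, the identity $\la\operatorname{div}_\theta(\Phi\nabla_\theta\log\lambda)\ra=0$ therefore gives
\[
\la(-\dot\Phi-\Phi)\tan^2\phi\ra\leq m\la\Phi T\ra.
\]
Choose $\Phi=\frac q{2-q}Y$. Using $\dot Y=-2qW$, $Y\leq qW$ and \eqref{Eq:IN}, we get
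\[
-\dot\Phi-\Phi\geq\frac q{2-q}\Big(2qW+\frac{2-3q}{2-q}Y\Big)\geq Wq^2.
\]
So the last term in $J$ may be replaced by $-\frac m2\Phi T$.

Let $A=\frac m2-\frac{d_n}4$. The quantity $\frac m2(1-\frac{qT}{2-q})-\frac\delta4$ is affine in $T$ and is at least $A$ for $T\leq0$. At $T=1$ it is at least $(1-q)(\frac m{2-q}-\frac m4-q)\geq0$, by Lemma \ref{Lem:F}(i). It is therefore at least $A(1-T_+)$, and
\begin{equation}\label{Eq:J}
R^2J\geq\Big\la\kappa\Big(A\frac{1-T_+}{\lambda^2}-\frac1{2\cos^2\phi}-\frac{m-1}2\Big)\Big\ra.
\end{equation}
We pair each direction having $T>0$ with the opposite one. The function $(1-T_+)/\lambda^2$ equals $(1+T)/\ell^2$ on the shorter ray and $\frac{1-T}{1+T}/\ell^2$ on the longer ray. The sum is at least $(2\sqrt2-1)/\ell^2\geq1.82/\ell^2$. Also $\cos^2\phi\geq\ell^2$.

\medskip\noindent\underline{Case 1:} $4\leq n\leq6$. Here $1.82A>1$. The first two terms in the bracket of \eqref{Eq:J} have a nonnegative sum on the shorter ray, where $\kappa$ is larger. On the longer ray $\lambda\geq\ell$, so $m\leq\kappa\leq m+4p_n/(R\ell)^2$. On the shorter ray $\kappa\leq m+4$. Hence
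\[
R^2J\geq\frac1{\ell^2}\Big(\frac m2(1.82A-1)-\frac{(m-1)p_n}{R^2}\Big)-\frac{(m-1)(m+2)}2\geq\frac13-\frac{(m-1)(m+2)}2,
\]
since the bracket exceeds $\frac14$ and $\ell^2\leq\frac34$. For $n=4,5,6$, this gives $R^2J>-4.7,\,-9,\,-14$, whereas $R_1^2\Gamma_n/4=4.875,\ 10.5,\ 28.5$. This contradicts \eqref{Eq:A}.

\medskip\noindent\underline{Case 2:} $n=3$. Here $A=\frac7{16}$, $2\leq\kappa\leq6$, and $\la\cos^{-2}\phi\ra=\frac{\arcsin\tau}{\tau\ell}\leq\frac\pi{2\ell}$. Hence
\[
R^2J\geq\frac{0.796}{\ell^2}-\frac{3\pi}{2\ell}-3>-10,
\]
whereas $R_1^2\Gamma_3/4=10.08$. This again contradicts \eqref{Eq:A}.

\subsection{The case $\tau\leq1/2$}

Now $r\leq\frac32R$. We take
\[
g=F(r)k(|x|),\qquad\rho=e^{\eta t},\qquad\text{where }t=\frac{r^2}{R^2},\quad\eta=\frac{2\beta^2\tau^2}{n-2}.
\]
By Lemma \ref{Lem:k}, $\eta\leq0.032$, $\eta t\leq0.072$ and $\rho\leq1.075$. Below, $k$ and $N$ are evaluated at $|x|$, so that $\nabla\log k=Nx$. Then
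\begin{equation}\label{Eq:zeta}
\dot g/g=q(r)+N\,x\cdot y,\qquad|\zeta|\leq Nr|a|\leq\beta\tau\sqrt t.
\end{equation}
By the equation for $F$ and \eqref{Eq:k}, $S=S_0+S_1$ with $S_0=2Nq(r)\,a\cdot y$ and
\[
S_1=2Nr^2\big(q(r)-q(|x|)\big)+(k^2-1)r^2\big(F^2(|x|)-F^2(r)\big).
\]

\begin{lemma}\label{Lem:S}
We have $|S_1|\leq\frac34rF(r)$ and $\|S_1\|_{L^2(B_R,\mu)}\leq\sigma_n\tau$.
\end{lemma}

\begin{proof}
Recall that $k^2-1\leq d_n/(R^2-d_n)$ and $N\leq\beta_n/R^2$. By \eqref{Eq:IN}, both differences in $S_1$ are bounded by $q_*=q((r-|a|)_+)$. Lemma \ref{Lem:F}(iii) gives $rq_*\leq|a|+\sqrt{p_n}$. Since $r^2W=r^2+\kappa$,
\[
\frac{|S_1|}{rF}\leq\Big(\frac{d_n}{R^2-d_n}+\frac{2\beta_n}{R^2}\Big)\Big(\big(\tfrac R2+\sqrt{p_n}\big)^2+m+4\Big)^{1/2}.
\]
The right side decreases in $R$. At $R_1$ it is below $0.15,\,0.74,\,0.55,\,0.47$ for $n=3,4,5,6$.

For a radial function $G$, integration along the segment from $0$ to $a$ gives
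\[
\big\|r^2(G(|x|)-G(r))\big\|^2_{L^2(\mu)}\leq\frac{|a|^2}{|\SS^{n-1}|}\sup_{a'\in[0,a]}\int_{\RR^n}r^{4-n}\big|\partial_e[G(|x-a'|)]\big|^2dx.
\]
We average over the spheres $|x-a'|=\varrho$. This bounds the right side by
\[
|a|^2\int_0^\infty\dot G(\varrho)^2M(\varrho)\frac{d\varrho}\varrho,\qquad
M=\begin{cases}\frac13(\varrho^2+\frac R2\varrho)&\text{if }n=3,\\ \frac14\varrho^2&\text{if }n=4,\\ \frac3{10}\varrho^2&\text{if }n=5,6.\end{cases}
\]
For $n=3$ we used $r\leq\varrho+\frac R2$. For $n=5,6$ we used the Cauchy-Schwarz inequality, the superharmonicity of $r^{8-2n}$, and $\la z^4\ra=\frac3{n(n+2)}<0.09$.

Let $P=M(\sqrt{p_n})$. By Lemma \ref{Lem:F}(iii), $qM\leq P$. If $G=F^2$, then $\dot G^2d\varrho/\varrho=q\,d(F^4)$, so the last integral is at most $P$. If $G=q$, then $\dot G^2d\varrho/\varrho\leq3q(1-q)|dq|$, so it is at most $\frac32P$. Hence
\[
\|S_1\|_{L^2(\mu)}\leq\tau\sqrt P\Big(\frac{Rd_n}{R^2-d_n}+\frac{\sqrt6\,\beta_n}R\Big).
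\]
The coefficient of $\tau$ decreases in $R$. At $R_1$ it is below $0.464,\,0.749,\,0.741,\,0.742$.
\end{proof}

\begin{lemma}\label{Lem:Int}
With $C=\beta_n^2\big(\frac{2m}{n-2}+\frac12\big)$,
\[
\int_{B_R}(\rho D-\dot\rho H)\,d\mu\geq-1.075\Big(\frac C2+\frac{3\sigma_n^2}{6n-14}+0.011\Big)\tau^2.
\]
\end{lemma}

\begin{proof}
We have $\rho D-\dot\rho H=\rho(D-2\eta tH)$, and
\begin{multline*}
D-2\eta tH=(b-\eta t)|\dot v|^2+\eta t|\nabla_\theta v|^2+2(\zeta\cdot\nabla_\theta v)\cdot\dot v+Sv\cdot\dot v\\
-m\eta ts+2(1+\dot g/g+\eta t)V.
\end{multline*}
If $r\geq|a|$, then $x\cdot y\geq0$. If $r\leq|a|$, then $2Nx\cdot y\geq-\beta/8\geq-0.045$ and $\eta t\leq0.008$. By \eqref{Eq:zeta}, it follows that $b-\eta t\geq n-2+2q-0.072$ everywhere, and that the coefficient of $V$ is at least $1.9$.

Since $g\geq F$, we have $rF(|v|-1)_+\leq\sqrt V$. Young's inequality, \eqref{Eq:zeta} and Lemma \ref{Lem:S} give
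\begin{align*}
2|\zeta||\nabla_\theta v||\dot v|&\leq\eta t|\nabla_\theta v|^2+\tfrac{n-2}2|\dot v|^2,\\
|S_0||v||\dot v|&\leq2q|\dot v|^2+\tfrac12\beta^2\tau^2ts,\\
|S_1||v||\dot v|&\leq\big(|S_1|+\tfrac34\sqrt V\big)|\dot v|\leq\tfrac3{6n-14}S_1^2+\tfrac32V+\big(\tfrac{n-2}2-\tfrac16+\tfrac3{32}\big)|\dot v|^2.
\end{align*}
As $\frac16-\frac3{32}>0.072$, we conclude that
\[
D-2\eta tH\geq-\frac{3S_1^2}{6n-14}-\big(C\tau^2ts-0.4V\big).
\]

It remains to bound the last bracket. Maximizing over $s$ and using $r^2W\leq r^2+9$, we have
\[
C\tau^2ts-0.4V\leq C\tau^2t+\frac{5C^2\tau^4(r^2+9)}{2R^4}.
\]
We use this for $r\geq0.01$. For $r\leq0.01$, any cube of side $2$ centred at $x$ lies in $B_R$. The interior gradient estimate \cite[(3.15)]{GT} then bounds all directional derivatives of $u$ by $n+\frac12<7$. So $|u|\leq7r$ and $s\leq442$ there. Finally $\int t\,d\mu=\frac12\la\lambda^2\ra\leq\frac12$. Since $C\leq0.45$, $\tau\leq\frac12$ and $R^2\geq30$, the other contributions add up to at most
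\[
\frac{5C^2\tau^4}{2R^4}\Big(\frac{R^2}2+9\log(150R)\Big)+\frac{0.0221\,C\tau^2}{R^2}\leq0.011\tau^2.
\]
The claim follows from Lemma \ref{Lem:S} and $\rho\leq1.075$.
\end{proof}

\begin{lemma}\label{Lem:Rem}
The average in \eqref{Eq:Bdry} is at least $-\frac m{2n}\big((10.2-n)\eta+3R^{-2}\big)\tau^2$.
\end{lemma}

\begin{proof}
Write $W_R=W(R)$. On $\partial B_R$ we have $g^2=W_R/W$. The derivative of $W$ with respect to $r^{-2}$ is $r^2qW$. Lemma \ref{Lem:F} and \eqref{Eq:WR} thus give
\[
0\leq\frac1W\,\frac{W-W_R}{r^{-2}-R^{-2}}\leq p_nW_R\leq2m,
\]
and hence $\frac14r^2W(1-g^2)^2\leq\frac m2(W-W_R)(1-\lambda^2)$. The average is therefore at least
\[
\frac m2\big\la(\rho W_R-1)(1-\lambda^2)\big\ra-\frac12\Big\la\Big((\rho-1)\lambda^2+\frac{\rho\kappa}{R^2}+\rho Wq^2\Big)\tan^2\phi\Big\ra.
\]
We use the bounds
\begin{gather*}
|\rho-e^\eta|\leq1.075\,\eta|1-\lambda^2|,\qquad e^\eta W_R-1\geq\eta+\frac m{R^2},\qquad\rho-1\leq1.075\cdot\tfrac94\eta,\\
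\kappa\leq m+\frac{4p_n}{R^2\lambda^2},\qquad Wq^2\leq\frac{(m+4)p_n}{R^4\lambda^4}.
\end{gather*}
With Lemma \ref{Lem:Avg}, they show that the average is at least $\frac m{2n}\tau^2$ times
\[
(n-2)\Big(\eta+\frac m{R^2}\Big)-1.075\,\eta\Big(\frac{17}4W_R+\frac{45}{16}\Big)-\frac{1.075}{R^2}\Big(\frac{4m}3+\frac{(3.7m+24)p_n}{R^2}\Big).
\]
By \eqref{Eq:WR}, the second term is at least $-8.2\eta$. For $n=3,4,5,6$, the third term is at least $-R^{-2}$ times $3.6,\ 9,\ 8.7,\ 9.5$ respectively. Each of these numbers is at most $m(n-2)+3$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{Prop:Large}]
Multiply \eqref{Eq:Poh} by $k(R)^2=W(R)$. Apply Lemmas \ref{Lem:Bdry}, \ref{Lem:Int} and \ref{Lem:Rem}, together with \eqref{Eq:WR}, \eqref{Eq:Gamma} and $\eta\leq\frac{\beta_n^2}{2(n-2)}$. After division by $\tau^2$ we obtain $L_n\leq U_n$, where
\begin{align*}
L_n&=\Gamma_n-\frac{3\beta_n^2}{4n}-\frac m{2n}\Big(\frac{(10.2-n)\beta_n^2}{2(n-2)}+\frac3{R_1^2}\Big),\\
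U_n&=\frac{1.075\,R_1^2}{R_1^2-d_n}\Big(\frac C2+\frac{3\sigma_n^2}{6n-14}+0.011\Big).
\end{align*}
The values in Table \ref{Tab} give:
\[
\begin{array}{c|cccc}
n&3&4&5&6\\ \hline
L_n\geq&0.248&0.515&0.62&1.09\\
U_n\leq&0.235&0.481&0.33&0.27
\end{array}
\]
So $L_n>U_n$ in each case, a contradiction.
\end{proof}

\appendix
\section{Some averages over the sphere}

\begin{lemma}\label{Lem:Avg}
Let $\lambda$ and $\phi$ be given by \eqref{Eq:geom}. Then
\[
\la1-\lambda^2\ra=\frac{n-2}n\tau^2,\qquad\la\lambda^2\tan^2\phi\ra\leq\frac mn\tau^2(1+\tau^2).
\]
If $3\leq n\leq6$ and $\tau\leq\frac12$, then also
\[
\la(1-\lambda^2)^2\ra\leq\frac{17}{4n}\tau^2,\qquad\la\lambda^{-2i}\tan^2\phi\ra\leq c_i\frac mn\tau^2\quad(i=0,1,2),
\]
with $c_0=\frac43$, $c_1=\frac94$ and $c_2=3.7$.
\end{lemma}

\begin{proof}
The even parts in $\theta$ of $\lambda^2$ and $\lambda^4$ are $\cos^2\phi+\tau^2z^2$ and $\ell^4+8\tau^2z^2\cos^2\phi$. We have $\cos^2\phi=\ell^2+\tau^2z^2\geq\max(\ell^2,z^2)$, $\la z^2\ra=\frac1n$ and $\la z^4\ra=\frac3{n(n+2)}$. This gives the first two claims and the value of $c_0$, as well as
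\[
\la(1-\lambda^2)^2\ra=\frac{4\tau^2}n+\frac{(n-2)(n-4)}{n(n+2)}\tau^4,\qquad\la\lambda^4\tan^2\phi\ra\leq\frac mn\tau^2\Big(\ell^2+\frac{8\tau^2}{n+2}\Big).
\]
The remaining bounds follow from these, since $\la\lambda^{-2i}\tan^2\phi\ra=\ell^{-4i}\la\lambda^{2i}\tan^2\phi\ra$ by \eqref{Eq:geom}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBH} F. Bethuel, H. Brezis and F. H\'elein, \emph{Ginzburg-Landau vortices}, Birkh\"auser, 1994.

\bibitem{Brezis23} H. Brezis, \emph{Some of my favorite open problems}, Rend. Lincei Mat. Appl. 34 (2023), 307--335.

\bibitem{CLWY} H.-G. Chen, Y. Liu, J. Wei and W. Yang, \emph{On Brezis' open problem 2.2}, arXiv:2608.15957.

\bibitem{CLWY2} H.-G. Chen, Y. Liu, J. Wei and W. Yang, \emph{On Brezis' open problem 2.4}, arXiv:2610.34979.

\bibitem{DLLM} Deng, Li, Liu and Ma, Theorem 1.1 of their work on Brezis' Open Problem 2.1, as quoted in the introduction of \cite{CLWY2}.

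\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{HH} R.-M. Herv\'e and M. Herv\'e, \emph{\'Etude qualitative des solutions r\'eelles d'une \'equation diff\'erentielle li\'ee \`a l'\'equation de Ginzburg-Landau}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 11 (1994), 427--440.

\bibitem{IN-IHP} R. Ignat and L. Nguyen, \emph{Local minimality of $\RR^N$-valued and $\SS^N$-valued Ginzburg-Landau vortex solutions in the unit ball $B^N$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 41 (2024); arXiv:2111.07669.

\bibitem{IN} R. Ignat and L. Nguyen, \emph{Global minimality of the degree-one Ginzburg-Landau vortex solution in the unit ball in dimensions $n\geq2$}, arXiv:2609.35398.

\bibitem{INSZ-ODE} R. Ignat, L. Nguyen, V. Slastikov and A. Zarnescu, \emph{Uniqueness results for an ODE related to a generalized Ginzburg-Landau model for liquid crystals}, SIAM J. Math. Anal. 46 (2014), 3390--3425.

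\bibitem{INSZ-CRAS} R. Ignat, L. Nguyen, V. Slastikov and A. Zarnescu, \emph{Uniqueness of degree-one Ginzburg-Landau vortex in the unit ball in dimensions $N\geq7$}, C. R. Math. Acad. Sci. Paris 356 (2018), 922--926.

\bibitem{INSZ-ENS} R. Ignat, L. Nguyen, V. Slastikov and A. Zarnescu, \emph{On the uniqueness of minimisers of Ginzburg-Landau functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 589--613.

\bibitem{JS} C. Ji and K. Sheng, \emph{A partial answer to Brezis' Open Problem 2.1}, arXiv:2608.21896.

\bibitem{MP} V. Millot and A. Pisante, \emph{Symmetry of local minimizers for the three-dimensional Ginzburg-Landau functional}, J. Eur. Math. Soc. 12 (2010), 1069--1096.

\bibitem{Mironescu} P. Mironescu, \emph{Les minimiseurs locaux pour l'\'equation de Ginzburg-Landau sont \`a sym\'etrie radiale}, C. R. Acad. Sci. Paris S\'er. I Math. 323 (1996), 593--598.

\bibitem{PR} F. Pacard and T. Rivi\`ere, \emph{Linear and nonlinear aspects of vortices}, Birkh\"auser, 2000.

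\bibitem{Pisante} A. Pisante, \emph{Two results on the equivariant Ginzburg-Landau vortex in arbitrary dimension}, J. Funct. Anal. 260 (2011), 892--905.

\end{thebibliography}
\end{document}
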